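\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\E}{\mathbb E}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathbb D}\newcommand{\ff}{\mathbf f}\newcommand{\bg}{\mathbf g}
\newcommand{\hh}{\mathbf h}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}\newcommand{\cQ}{\mathcal Q}\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\epsilon}\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\h}{h}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Bilinear averages along arbitrary polynomials]{Pointwise ergodic theorems for bilinear averages along arbitrary pairs of polynomials}
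\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T,S$ be commuting invertible measure-preserving transformations of a $\sigma$-finite measure space, and let $P,Q\in\Z[n]$ be arbitrary. We prove that
\[\frac1N\sum_{n=1}^N f(T^{P(n)}x)\,g(S^{Q(n)}x)\]
converges in norm and almost everywhere for $f\in L^{p_1}$, $g\in L^{p_2}$ with $p_1,p_2<\infty$ and $\frac1{p_1}+\frac1{p_2}<1$. This answers Bergelson's question of 1996 for two transformations. The theorems of Krause--Mirek--Tao and Kosz--Mirek--Peluse--Wan--Wright require $\deg P\ne\deg Q$. The proof combines an inverse theorem with polynomial bounds for corners of equal degree, a matrix energy argument, and a separate analysis of the large prime factors of the major arc denominators.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Bilinear polynomial averages}
A \emph{system} is a $\sigma$-finite measure space $(X,\mu)$ with two commuting invertible measure-preserving maps $T,S$. We write $Tf=f\circ T$, and for $P,Q\in\Z[n]$ we put
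\[A_N^{P,Q}(f,g)=\E_{n\in[N]}\,T^{P(n)}f\cdot S^{Q(n)}g .\]
Bergelson \cite[Question 9]{Ber} asked whether these averages, and their analogues with more transformations, converge almost everywhere for bounded functions on a probability space. The question is a commutative case of the Furstenberg--Bergelson--Leibman conjecture \cite{BL}. Norm convergence in that setting is a theorem of Walsh \cite{W}.

\subsection{Earlier results}
For one function the answer was given by Bourgain \cite{B1}; see \cite[\S1]{KMT} for this formulation.

\begin{theorem}[Linear polynomial averages]\label{lin}
If $1<p<\infty$ and $f\in L^p(X)$, then $\E_{n\in[N]}T^{P(n)}f$ converges almost everywhere, and its maximal function has $L^p$ norm $O_{p,P}(\|f\|_p)$.
\end{theorem}

Krause, Mirek and Tao \cite{KMT} proved the next theorem for $T=S$, $P(n)=n$. The general case, and its extension to any number of transformations, is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}.

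\begin{theorem}[Distinct degrees]\label{dist}
Let $P,Q$ have distinct positive degrees, and let $1<p_1,p_2<\infty$ with $\frac1p=\frac1{p_1}+\frac1{p_2}\le1$. For $f\in L^{p_1}$, $g\in L^{p_2}$ the averages $A_N^{P,Q}(f,g)$ converge in $L^p$ and almost everywhere. They satisfy a maximal inequality, and lacunary $r$-variational inequalities for $r>2$.
\end{theorem}

For equal degrees, Bourgain's double recurrence theorem \cite{B2} covers linear polynomials with $T=S$. Linear iterates of commuting transformations have been treated in distal systems \cite{DS}.

\subsection{The main result}
We remove every assumption on the polynomials.

\begin{theorem}[Main theorem]\label{main}
Let $(X,\mu,T,S)$ be a system and $P,Q\in\Z[n]$. Let $f\in L^{p_1}(X)$, $g\in L^{p_2}(X)$, where $1<p_1,p_2<\infty$ and $\frac1p=\frac1{p_1}+\frac1{p_2}<1$.
\begin{itemize}
\item[(i)] (Mean ergodic theorem) $A_N^{P,Q}(f,g)$ converges in $L^p(X)$.
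\item[(ii)] (Pointwise ergodic theorem) $A_N^{P,Q}(f,g)$ converges almost everywhere.
\item[(iii)] (Maximal ergodic theorem) $\|\sup_N|A_N^{P,Q}(f,g)|\|_p\ls_{p_1,p_2,P,Q}\|f\|_{p_1}\|g\|_{p_2}$.
\end{itemize}
\end{theorem}

Some comments on the statement follow.
\begin{enumerate}
\item The substance is part (ii) for $\deg P=\deg Q$, for example for $(n^2,n^2+n)$ or $(n^2,n^2)$. Part (iii) is a standard consequence of Theorem \ref{lin}. Taking $T=S$ settles the pointwise convergence part of the bilinear case of the third open question in \cite{KMT}.
\item Suppose that $X$ is a probability space, $T,S$ are totally ergodic and $1,P,Q$ are linearly independent. By the norm convergence theorem of Frantzikinakis and Kuca \cite{FK}, the limit in (ii) is then $\int f\int g$.
\item Unlike in Theorem \ref{dist}, the condition $p>1$ is needed in (iii) for every pair of equal positive degree; see Section \ref{s:fail}.
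\item We prove no variational inequality. For distinct degrees Theorem \ref{dist} therefore remains the stronger statement.
\end{enumerate}

\subsection{Overview of the proof}
One may assume that $P,Q$ have the same degree $d$ and the same leading coefficient. Suppose $Q-P$ has degree $d'\ge1$. At frequencies whose distance to a rational lies between $N^{-d}$ and $N^{-d'}$, the shifts $P(n)$ and $Q(n)$ cannot be told apart, and neither can be neglected. So even for independent polynomials the major arc model contains the linear averages $\E_mT^mf\cdot S^mg$, which are modulation invariant. The paraproduct analysis of \cite{KMT,KMPWW} does not apply to them. We proceed in three steps.

\subsubsection{A single scale}
We show that bilinear operators built from the polynomial average are controlled by the supremum of their symbols. The degree lowering and the use of nilsequences follow Kravitz, Kuca and Leng \cite{KKL2}, who treated $P=Q$ with quasipolynomial bounds. Such bounds are too weak here. We use them only to restrict a phase function to a short list of values, and then recover polynomial bounds by the circle method and a $TT^*$ argument in the style of \cite{SW}.

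\subsubsection{Large scales}
When $N$ exceeds a common denominator of the major arcs, we use a Hilbert space valued maximal inequality for linear averages, Theorem \ref{max}. The idea of bounding a triangular trace by the dissipation of a matrix energy comes from the recent work on the triangular Hilbert transform \cite{OAI}; see also \cite{THT}. We prove the version we need. It is combined with $L^p$-improving estimates and chaining, in the spirit of \cite{B1,KMT}.

\subsubsection{Small scales}
Here large primes prevent the use of a common denominator. For independent polynomials only the primes shared by the frequencies of $f$ and $g$ matter, and a sunflower argument isolates a single denominator. (Sunflowers were used in Ionescu--Wainger theory in \cite{T}.) For $P=Q$ we prove a square function estimate, using telescoping as in \cite{DKST} and square root cancellation on curves.

\subsection{Open questions}
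Our argument does not treat three transformations with polynomials of equal degree. It also leaves open the variational inequality for equal degrees, and pointwise convergence when $p=1$.

\section{Notation}

We write $[N]=\{1,\dots,\lfloor N\rfloor\}$ and $e(x)=e^{2\pi ix}$, and $\E$ denotes an average. The constants $c,C>0$ may change from line to line. They and the implied constants may depend on $P,Q$ and on fixed cutoffs. We put $\eps_N=\exp(-\log^cN)$. The letter $\ell$ denotes a prime, $v_\ell$ its valuation, and $\hat\Z=\prod_\ell\Z_\ell$. The \emph{height} $\h(\theta)$ of $\theta\in(\Q/\Z)^k$ is its order, and $\theta_\ell$ is its $\ell$-primary part.

We set $\hat\kappa(\xi)=\sum_m\kappa(m)e(m\cdot\xi)$, and similarly on $\R^k$. A multiplier $\sigma(\xi)$ acts as $\sigma(T)$ by the spectral theorem. Fix an even smooth $\eta$, nonincreasing on $[0,\infty)$, with $1_{[-1/2,1/2]}\le\eta\le1_{[-1,1]}$. Its inverse Fourier transform is $\check\eta$. For $\varphi$ on $\R$ let $\varphi_t=t^{-1}\varphi(\cdot/t)$. The Poisson kernels $\wp_t$ on $\Z$ are given by $\hat\wp_t(\xi)=e^{-2\pi t\|\xi\|}$. They form a semigroup of symmetric probability measures, with $\wp_t(m)\sim t/(t^2+m^2)$ for $t\ge1$.

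Put $U=ST^{-1}$. For $\kappa\in\ell^1(\Z^2)$ let
\[A[\kappa]=A[\kappa](f,g)=\sum_m\kappa(m)\,T^{m_1}f\cdot S^{m_2}g .\]
Let $\|\kappa\|_*$ be the supremum of $\|A[\kappa](f,g)\|_2$ over probability systems and $1$-bounded $f,g$. A function on $\Z$ is regarded as a kernel on the diagonal $m_1=m_2$.

We use the $L^2$ bound for the $r$-variation of Birkhoff averages, $r>2$ \cite{JKRW}. By partial summation it extends to $\sum_j\varphi_t(j)T^j$, for Schwartz $\varphi$ and lacunary $t\ge1$. We also use the following form of \cite{IW}, found in \cite[\S5 and Appendix A]{KMT} with $2^l=K^{C_0}$ and $\rho=1/(2C_0)$.

\begin{theorem}[Ionescu--Wainger projections]\label{iw}
Fix an integer $C_0\ge1$, let $D=4C_0+1$, and let $K$ be a large power of two. Put $K_1=\lfloor K^{1/4}\rfloor+1$ and $W=(K_1!)^D$. Let $\cQ$ be the set of products of at most $D$ distinct primes from $(K_1,K^{C_0}]$, and let $\Sigma=\bigcup_{q\in\cQ}(Wq^D)^{-1}\Z/\Z$. Then $\Sigma$ contains all fractions of height at most $K^{C_0}$. For every power of two $H\ge2^{K/4}$ and $1<r<\infty$, the multiplier $\sum_{\theta\in\Sigma}\eta(H(\xi-\theta))$ has $L^r$ norm $O_{C_0,r}(\log K)$.
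\end{theorem}

\section{Approximation by periodic models}\label{s:red}

\subsection{Standard reductions}
Part (iii) of Theorem \ref{main} follows from Theorem \ref{lin} and H\"older's inequality in $n$ with exponents $p_1/p,p_2/p$. Given (iii), it suffices to prove (ii) for real $1$-bounded $f,g$ with supports of finite measure. By Theorems \ref{lin} and \ref{dist} we may assume $\deg P=\deg Q=d\ge1$. We may also assume $P(0)=Q(0)=0$.

Let $X_T$ be the essential union of the $T$-invariant sets of finite measure, and define $X_S$ likewise. The limit of $\E_nT^{P(n)}|f|$ lies in the closed span of the $L^2$ eigenfunctions of $T$, so it vanishes off $X_T$. Hence our averages tend to zero off $X_T\cap X_S$. If $E,E'$ have finite measure and are invariant under $T,S$ respectively, the projection of $1_E$ to the $S$-invariant functions is jointly invariant and positive on $E\cap E'$. So $X_T\cap X_S$ is covered by jointly invariant sets of finite measure. \emph{From now on systems are probability systems, and $f,g$ are $1$-bounded unless stated otherwise.}

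Inverting $T$ or $S$ if necessary, let the leading coefficients be $a,b>0$. On a tower $X\times[b]\times[a]$ we have $T=T_1^b$ and $S=S_1^a$ with $T_1,S_1$ commuting. So we may assume that the leading coefficients agree. With $R=Q-P$ there are two cases:
\[\text{Case I: }\ d'=\deg R\in[1,d-1];\qquad\qquad\text{Case II: }\ R=0 .\]
Fix $\phi\in C_c^\infty(0,1)$ with $\phi\ge0$ and $\int\phi=1$. Let $\nu_N$ be the law of $(P(n),Q(n))$ when $n$ has weight proportional to $\phi(n/N)$. Put $A_N=A[\nu_N]$ and $t=N^d$. As $f,g$ are bounded, it suffices to prove that $A_N$ converges almost everywhere along $\D=\{N_02^k:k\ge0\}$, for each $\phi$ and each large real $N_0$. Below, $N$ ranges over $\D$.

\subsection{The models}
Let
\[G(\theta)=\E_{n\in\hat\Z}e(\theta_1P(n)+\theta_2Q(n)),\qquad I_N(\xi)=\int\phi(u)e(\xi_1P(Nu)+\xi_2Q(Nu))\,du .\]
In Case I the estimates of Hua and van der Corput give
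\begin{equation}\label{decay}
|G(\theta)|\ls\h(\theta)^{-c},\qquad|I_N(\xi)|\ls|\xi|_N^{-1/d},\qquad|\xi|_N:=N^d|\xi_1+\xi_2|+N^{d'}|\xi_2| .
\end{equation}
By Weyl's inequality, if $|\hat\nu_N(\xi)|\ge\delta\ge N^{-c}$ then for some $\theta$
\begin{equation}\label{weyl}
\h(\theta)+|\xi-\theta|_N\ls\delta^{-C}.
\end{equation}
On such arcs $\hat\nu_N(\xi)=G(\theta)I_N(\xi-\theta)+O(\delta^{-C}/N)$. In Case II the same statements hold in the single variable $\xi_1+\xi_2$.

Let $\nu^W$ be the law of $(P(n),Q(n))$ on $\G^2$, where $\G=\Z/W\Z$. A function $\omega$ on $\G^2$ is \emph{$\delta$-small} if $\omega=\nu^W*\lambda$ with $\sum|\lambda|\ls1$, and $\|\hat\omega\|_\infty\le\delta$. In Case II we require $\lambda$ to be supported on the diagonal. Put $\cL(W)=\prod_{\ell\mid W}(1+1/\ell)$.

In Case I we thicken the curve. Let $\Theta_N(v)=\check\eta_{N^{d-1/2}}(v_1)\,\check\eta_{N^{d'-1/2}}(v_2-v_1)$ and
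\[\Phi_N(v)=\int\phi(u)\,\Theta_N\big(v-(P(Nu),Q(Nu))\big)\,du,\qquad M_N^\omega=A[W^2\omega\Phi_N].\]
The symbol of $M_N^\omega$ is $\sum_\theta\hat\omega(\theta)\hat\Phi_N(\xi-\theta)$. Splitting $n$ into classes modulo $W\le N^{1/10}$ gives
\begin{equation}\label{thick}
\|W^2\omega\Phi_N-\nu_N*(W^2\lambda\Theta_N)\|_{\ell^1}\ls WN^{-1/2},\qquad\|W^2\lambda\Theta_N\|_{\ell^1}\ls1 .
\end{equation}
In Case II let $\Phi\in C_c^\infty$ be the density of the image of $\phi(u)du$ under the leading term of $P$, and put $M_N^\omega=A[W\omega(m,m)\Phi_t(m)]$. In both cases $M_N^W$ means $M_N^{\nu^W}$.

\subsection{Three estimates}
Define the local cut norm
\[\|F\|_\square=\int_X\sup_{|a|,|b|\le1}\big|\E_{x,y\in[t]}\,a(x)b(y)F(T^xS^yz)\big|\,d\mu(z).\]
Absorbing $b$ into $f$ and $a$ into $g$ turns the inner average for $A[\kappa]$ into a convolution form. So Plancherel's theorem gives
\begin{equation}\label{cut}
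\|A[\kappa](f,g)\|_\square\ls\|\hat\kappa\|_\infty+\sum_{|m|>Ct}|\kappa(m)| .
\end{equation}
The last sum will always be negligible.

\begin{theorem}[Single scale estimate]\label{single}
If $\|\lambda\|_{\ell^1(\Z^2)}\le1$ and $\cD=A[\nu_N*\lambda](f,g)$, then $\|\cD\|_2\ls\|\cD\|_\square^c+\eps_N$. In Case II, also $|\int f_0A_N|\ls\|f_0\|_\square^c+\eps_N$ for $1$-bounded $f_0$.
\end{theorem}

\begin{theorem}[Large-scale estimate]\label{large}
If $\omega$ is $\delta$-small and $N_*\ge\max(W^{10},e^{1/\delta})$, then
\[\Big\|\sup_{N\ge N_*}|M_N^\omega|\Big\|_1\ls\delta^c\cL(W)^C .\]
Moreover $M_N^W$ converges almost everywhere for each fixed $W$.
\end{theorem}

Fix a large integer $C_0$ and a small $\iota>0$. For a large power of two $K$ let $W_K=(K_1!)^D$, where $D=4C_0+1$, and $K_1=\lfloor K^{1/4}\rfloor+1$ in Case I, $K_1=\lfloor K^{1-\iota}\rfloor$ in Case II.

\begin{theorem}[Small-scale estimate]\label{small}
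There are functions $E_K$ with $\|E_K\|_1\ls_\iota K^{-c_\iota}$, $c_\iota>0$, such that
\[\sup_{2^K\le N<2^{2K}}|A_N-M_N^{W_K}|\le C\iota+E_K ,\]
where $C$ does not depend on $\iota$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{decay}, $M_N^{W_K}-M_N^{W_{K/2}}=M_N^\omega$ with $\omega$ being $K^{-c}$-small. Also $\cL(W_K)\ls\log K$. Apply Theorem \ref{large} with $N_*=2^K$ and Theorem \ref{small}, and sum over the powers of two $K\ge K_0$. This gives
\[\Big\|\sup_{N\ge2^{K_0}}|A_N-M_N^{W_{K_0}}|\Big\|_1\le C\iota+O_\iota(K_0^{-c_\iota}).\]
Since $M_N^{W_{K_0}}$ converges almost everywhere, we conclude by letting $K_0\to\infty$ and then $\iota\to0$.
\end{proof}

\section{Arithmetic estimates}

\subsection{Maximally modulated averages}
This subsection concerns Case I.

\begin{lemma}\label{local}
For $b\ge1$, and with $n$ and the argument of $F$ ranging over $\prod_{\ell\mid b}\Z_\ell$,
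\[\Big\|\sup_{\h(\beta)=b}\big|\E_ne(\beta P(n))F(\cdot+Q(n))\big|\Big\|_2\ls b^{-c}\|F\|_2 .\]
\end{lemma}

\begin{proof}
Let $k_{\beta,\beta'}$ be the density of the image of $e(\beta P(n)-\beta'P(n'))\,dn\,dn'$ under $Q(n)-Q(n')$. By $TT^*$ and Schur's test it suffices to show $\int\sup_{\beta,\beta'}|k_{\beta,\beta'}|\ls b^{-c}$. This integral factors over primes, so let $b=\ell^j$, $\beta=u/b$, $\beta'=u'/b$. We may assume $b$ is large. Put
\[\partial=Q'(n')\partial_n+Q'(n)\partial_{n'},\quad Y=P'(n)Q'(n'),\quad Y'=P'(n')Q'(n),\quad V=uY-u'Y' .\]
Then $\partial$ annihilates $Q(n)-Q(n')$, and $V=\partial(uP(n)-u'P(n'))$. With $Z=Y'\partial Y-Y\partial Y'$ we have
\begin{equation}\label{Z}
uZ=Y'\,\partial V-V\,\partial Y' .
\end{equation}
The polynomial $Z$ is nonzero. Indeed $Z/(YY')=Q'(n)Q'(n')(\sigma(n)-\sigma(n'))$, where $\sigma=(P'/Q')'/P'$ is nonzero and vanishes at infinity.

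Let $v=\lfloor j/10\rfloor$, and call $(n,n')$ \emph{good} if $v_\ell(Z(n,n')Q'(n))\le v$. The other pairs have measure $O(\ell^{-c(v+1)})$ and may be discarded. By Hensel's lemma the good part of $k$ has period $\ell^{j+v}$. Its value at $h$ is therefore $\ell^{j+v}$ times the integral of the exponential over the good pairs with $Q(n)-Q(n')\equiv h\pmod{\ell^{j+v}}$.

If $j=1$ this is $\ell^{-1}$ times a sum over a curve over $\F_\ell$. By \eqref{Z} the phase is nonconstant on every component containing a good point. Bombieri's bound for exponential sums along curves \cite{Bom} gives $O(\ell^{-1/2})$.

If $j\ge2$, let $i=\lceil(j+v)/2\rceil$, so that $j-i-v\gtrsim j$. On a coset $(n_0,n_0')+\ell^i\Z_\ell^2$, translation by $\ell^i(Q'(n_0'),Q'(n_0))$ preserves the congruence and multiplies the exponential by $e(\ell^{i-j}V)$. So only cosets with $\ell^{j-i}\mid V$ contribute. On these $v_\ell(\partial V)\le v$ by \eqref{Z}, and $\partial V$ is the Jacobian of $(Q(n)-Q(n'),V)$. Changing variables and using B\'ezout's theorem, we obtain the bound $O(\ell^{v-(j-i)})$.
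\end{proof}

\begin{lemma}\label{twist}
Let $1\le H\le L$, and let $I$ be an interval of length at least $L^{4\log(2L)}$. For all numbers $a_\xi$,
\[\E_{y\in I}\sup_{H<\h(\beta)\le2H}\Big|\sum_{\h(\xi)\le L}G(\beta,\xi)a_\xi e(\xi y)\Big|^2\ls H^{-c}\sum_\xi|a_\xi|^2 .\]
\end{lemma}

\begin{proof}
The difference $G(\beta_\ell,\xi_\ell)-G(\beta_\ell,0)G(0,\xi_\ell)$ vanishes unless $\beta_\ell,\xi_\ell\ne0$. Let $\xi^{(q)}$ be the prime-to-$q$ part of $\xi$. Expanding the product over $\ell$, the sum becomes
\[\sum_qG(\beta^{(q)},0)\,\E_{n\in\prod_{\ell\mid q}\Z_\ell}\prod_{\ell\mid q}\big(e(\beta_\ell P(n))-G(\beta_\ell,0)\big)\,F_q(y+Q(n)).\]
Here $q$ runs over the $H^{o(1)}$ squarefree divisors of $\h(\beta)$, $F_q(y)=\sum_{q\mid\h(\xi)}G(0,\xi^{(q)})a_\xi e(\xi y)$, and $Q(n)$ shifts only the coordinates $\ell\mid q$. By Cauchy--Schwarz we may bound the mean square of the supremum for each $q\le2H$, and then sum over $q$. Fix a small $\eps>0$.

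For the frequencies with $\h(\xi^{(q)})>H^\eps$, take absolute values inside $\E_n$ and use the large sieve. If $\xi$ occurs for some $q$, it occurs for at most $(H\h(\xi^{(q)}))^{o(1)}$ values of $q$. So \eqref{decay} bounds the total by $H^{-c\eps}\sum|a_\xi|^2$.

Otherwise fix one of the $H^{2\eps}$ values of $\xi^{(q)}$. The supremum is then periodic in $y$, with period at most $|I|$. Expand the product over $\ell\mid q$. Fix the height $b$ of the part of $\beta$ that stays in an exponential; there are $H^{o(1)}$ choices. Lemma \ref{local} and \eqref{decay} give an operator norm $O(b^{-c}(H/b)^{-c})$. This suffices if $\eps$ is small.
\end{proof}

\subsection{Major arc weights}
This subsection concerns Case II. Let $w_b(m)$ be the number of solutions of $P(n)\equiv m\pmod b$. Put $\chi_{\ell^j}=w_{\ell^j}-w_{\ell^{j-1}}$ and extend multiplicatively. Then $w_W=\sum_{b\mid W}\chi_b$, and the frequencies of $\chi_b$ have height $b$. By \eqref{decay} and \eqref{weyl},
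\begin{equation}\label{circle}
\Big\|\hat\nu_N-\Big(\Phi_t\sum_{b\le L}\chi_b\Big)^\wedge\Big\|_\infty\ls L^{-c}\qquad\text{for }L=\exp(\log^{1/3}N).
\end{equation}
For $j\ge2$, Hensel's lemma shows that only $n$ with $\ell^{\lfloor j/2\rfloor}\mid P'(n)$ contribute to $\chi_{\ell^j}$. Hence
\begin{equation}\label{tau}
\E|\chi_{\ell^j}|\ls\tau(\ell^j):=\ell^{-\max(1,cj)}\qquad(j\ge2).
\end{equation}
Extend $\tau$ multiplicatively. Each $b$ is uniquely a product $aq$ of coprime factors with $a$ squarefull and $q$ squarefree, and $\sum_{a\le L}\E|\chi_a|\le L^{o(1)}$.

Let $\varphi$ be Schwartz, and let $\omega_1$ have period $V$. Up to $O(\|\omega_1\omega_2\|_\infty V/t)$, the function $A[\varphi_t\omega_1\omega_2]$ is the average over $s\in[V]$ of $\omega_1(s)A[\varphi_{t/V}\,\omega_2(V\cdot+s)](T^sf,S^sg)$, formed with $T^V,S^V$. We call this \emph{freezing} $\omega_1$. It costs a factor $\E|\omega_1|$.

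\begin{lemma}\label{weights}
Let $\cS\subset[L]$ and $\omega(m)=\sum_{b\in\cS}\chi_b(Vm+s)$, with $V$ coprime to every $b\in\cS$. Write $\omega(m+h)\omega(m)=\sum_\theta c_h(\theta)e(\theta m)$. Let $\eps>0$, $2\le r<\infty$ and $t\ge L^{C(r,\eps)}$.
\begin{itemize}
\item[(i)] If $\cS$ consists of squarefree numbers, then
\[\sum_h\wp_t(h)\max_\theta\big(\h(\theta)^{1/2}|c_h(\theta)|\big)^r\ls L^\eps,\quad\|A[\varphi_t\omega]\|_r\ls L^\eps,\quad\|A[\varphi_t\omega]\|_2\ls L^\eps(\min\cS)^{-c}.\]
\item[(ii)] If $\cS$ consists of squarefull numbers, then $\|A[\varphi_t\omega]\|_2^2\ls L^\eps\max_{a\in\cS}\tau(a)$.
\item[(iii)] If $\cS\subset(L/2,L]$, then $\|A[\varphi_t\omega]\|_r\ls L^{-c_r}$.
\end{itemize}
\end{lemma}

\begin{proof}
For even $u$ and $\hh\in\Z^u$, let $c_\hh(\theta)$ be the Fourier coefficients of $\prod_i\omega(m+h_i)$. Expand the $u$-th power of $|A[\varphi_t\omega]|$ with summation variables $m+h_i$, $h_1=0$. For fixed $\hh$ the integrals have the form $\int f'\,U^mg'$ with $f',g'$ bounded. The frequencies $\theta$ are well separated, so the spectral theorem gives
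\begin{equation}\label{mom}
\|A[\varphi_t\omega]\|_u^u\ls\sum_{h_2,\dots,h_u}\prod_{i\ge2}\wp_t(h_i)\,\max_\theta|c_\hh(\theta)| .
\end{equation}

(i) Expand the mean of $|c_\hh(\theta)|^{2k}$ over $\hh\in\hat\Z^u$. Each term factors over primes. The factor at $\ell$ is the mean of a product of $2k$ functions $\E_me(-\theta_\ell m)\prod_{i\in I}\chi_\ell(V(m+h_i)+s)$ or their conjugates, with $I\subset[u]$. If $\theta_\ell\ne0$, each is $O(\ell^{-1/2})$ by Bombieri's bound on the curves $\{P(n_i)=V(m+h_i)+s\}$, since $m$ is nonconstant on every component. If $\theta_\ell=0$ and $I\ne\emptyset$, the function is bounded and has mean zero. Its mean square is at most $C\|\hat\chi_\ell\|_4^4\ls1/\ell$, by Weil's bound. Hence
\[\E_\hh|c_\hh(\theta)|^{2k}\le\prod_{\ell\mid\h(\theta)}C_k\ell^{-k}\prod_{\ell\le L}(1+C_k/\ell)\ls_kL\,\h(\theta)^{-k}.\]
All heights in this expansion are $L^{O_k(1)}$, so the Poisson average differs negligibly from the mean. Summing over the $L^{2u}$ possible $\theta$ and taking $k$ large proves the first two bounds.

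For the third, the frequencies with $\h(\theta)>H$ contribute $O(L^\eps H^{-1/2})$ to $\|A[\varphi_t\omega]\|_2^2$. A single $\theta$ contributes at most $\|\hat\omega\|_\infty^2\sum_\xi\|A[\varphi_te(\xi\,\cdot)]\|_2^2$, where $\xi$ runs over the frequencies of $\omega$. By Weil's bound and the large sieve this is $O(L^\eps/\min\cS)$. Take $H=(\min\cS)^{1/3}$.

(ii) For $a,a'\in\cS$ write $a=ba_1$, $a'=b'a_1'$, where $b,b'$ are the parts at the common primes. The pair contributes at most $\E_m|\chi_b(V(m+h)+s)\chi_{b'}(Vm+s)|\cdot\E|\chi_{a_1}|\,\E|\chi_{a_1'}|$ to $c_h(\theta)$. It contributes nothing unless $a_1a_1'$ is the prime-to-$b$ part of $\h(\theta)$, which leaves $L^{o(1)}$ pairs for each $b,b',\theta$. With $\tau_*=\max_\cS\tau$ we have $\tau(a_1)\tau(a_1')\le\tau_*(\tau(b)\tau(b'))^{-1/2}$. So \eqref{mom} is at most $L^{o(1)}\tau_*\sum(\tau(b)\tau(b'))^{1/2}$. The sum is over $b,b'\le L$ with the same prime factors, and is at most $\prod_{\ell\le L}(1+C/\ell)$.

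(iii) Write $b=aq$. Freezing $\chi_a$ and using (i) gives the bound $L^\eps$ in every $L^r$. It also gives a power saving in $L^2$ for the terms with $q>L^{c_1}$. For the other terms freeze $\chi_q$ and use (ii), with $c_1$ small. Now interpolate.
\end{proof}

\section{The single scale estimate: degree lowering}

In this section $p\sim t$ is a prime exceeding a large multiple of $t$, and $\E_n$ carries the weight $\phi(n/N)$. Let $\|F\|_{s,s'}$ be the box norm on $\F_p^2$ with $s$ differences along $\F_pe_1$ and $s'$ along $\F_pe_2$.

We use the concatenation theorem \cite[Theorem 1.1]{KKL1} in the following form. There is $s_0$ such that, for $1$-bounded $f_i$ and $N\ge C\delta^{-C}$, the inequality
\begin{equation}\label{count}
|\E_{x,y}\E_nf_0(x,y)f_1(x+P(n),y)f_2(x,y+Q(n))|\ge\delta
\end{equation}
implies $\|f_0\|_{s_0,s_0}\gtrsim\delta^C$, and the same bound for $f_2$ in the directions $e_2$, $e_2-e_1$. The theorem is stated on $\Z^2$ with sharp cutoffs. To transfer it, sum by parts in $n$ and cut the function to a small parallelogram. Since the average over any one difference is nonnegative, one can then enlarge the difference sets to subgroups and remove the cutoff.

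Fix $\eps_N\le\delta<1/2$. A quantity is \emph{moderate} if it is at most $\exp(C\log^C(1/\delta))$. We take the constant in $\eps_N$ so small that all moderate quantities below are at most $\exp(\log^{1/4}N)$. A nilsequence is moderate if it has bounded degree, dimension $O(\log^C(1/\delta))$, and moderate complexity and Lipschitz norm. A real polynomial is \emph{major at scale $M$} if, for a moderate $L$, some multiple of it by an integer in $[L]$ has $j$-th coefficient within $LM^{-j}$ of $\Z$ for all $j\ge1$.

\begin{lemma}\label{nil}
Let $\psi$ be a moderate nilsequence and $L$ moderate. Consider the $\alpha\in\R/\Z$ such that
\[\Big|\sum_{n\in J}e(\alpha P(n))\,\psi(y+Q(n))\Big|\ge N/L\]
for some integer $y=O(t)$ and some progression $J\subset[N]$. They are covered by a moderate number of arcs of length $1/t$.
\end{lemma}

\begin{proof}
Suppose $\rho$ is a polynomial of bounded degree and $\rho(y+Q(n))+k\alpha P(n)$ is major at scale $N$. Write $P=Q-R$, and inspect the coefficients of $n^{jd}$ in decreasing order of $j$. Since $\deg R<d$, we find that
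\begin{equation}\label{major}
\rho(m)+k\alpha m\quad\text{is major at scale }t.
\end{equation}
For given $\rho$ and moderate $k\ne0$, this confines $\alpha$ as required.

Write $\psi(m)=F(\mathsf g(m)\Gamma)$ on $\mathsf G/\Gamma$, and induct on the step $s$ of $\mathsf G$. After a vertical Fourier expansion with moderately many terms, $F$ has a frequency $\xi$ on the last term of the lower central series. If $s\le1$, then $\psi$ is a multiple of $e(\rho(m))$, and Weyl's inequality gives \eqref{major} with $k=1$. If $s\ge2$ and $\xi=0$, pass to the quotient.

Otherwise apply the main theorem of Leng \cite{L} to $n\mapsto(\mathsf g(y+Q(n)),\alpha P(n))\in\mathsf G\times\R$ along $J$. It gives at most $\dim\mathsf G+1$ horizontal characters $(\zeta_i,k_i)$ of moderate size. Their compositions with this sequence are major, and $\xi$ annihilates all $s$-fold commutators from their common kernel. There are moderately many such tuples, so fix one. Then \eqref{major} holds with $\rho=\zeta_i\circ\mathsf g$ and $k=k_i$. We are done if some $k_i\ne0$.

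If all $k_i$ vanish, \cite[Lemma A.1]{L} factors $\mathsf g$, with moderate bounds and independently of $y,\alpha$. The factors are a smooth sequence, a sequence in $\bigcap_i\ker\zeta_i$, and a rational sequence. Partition $[-Ct,Ct]$ into moderately many progressions on which the outer factors can be frozen. On each of them $\psi$ is, up to an acceptable error, a moderate nilsequence on a conjugate of $\bigcap_i\ker\zeta_i$ modulo $\ker\xi$. This group has step less than $s$. Partition $J$ accordingly and use the induction hypothesis.
\end{proof}

\begin{proposition}[Popular frequencies]\label{pop}
Let $E\subset\F_p$ and $\alpha\colon E\to p^{-1}\Z/\Z$. If the operator
\[BF(y)=1_E(y)\,\E_ne(\alpha(y)P(n))F(y+Q(n))\]
has norm at least $\delta$ on $L^2(\F_p)$, then $\alpha$ takes some value at least $c\delta^Cp$ times.
\end{proposition}

\begin{proof}
By the $L^p$-improving inequality for polynomial averages \cite{HKLMY}, $B$ is bounded from $L^s$ to $L^{s'}$ for some $s<2$. By interpolation we may instead assume $\|B\|_{\infty\to1}\ge\delta$.

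\emph{A short list.} Choose a $1$-bounded $b$ such that $F=B^*b$ has $\|F\|_1\ge\delta$. Then $|\langle BF,b\rangle|\ge\delta^2$. This is \eqref{count} with $f_1=e(\alpha(y)x)$ and $f_2=F(y)$, so $\|F\|_{U^{2s_0}}\gtrsim\delta^C$. By the quasipolynomial inverse theorem \cite[Theorem 1.2]{LSS}, $F$ has correlation at least $1/L$ with $\psi1_I$, where $\psi,L$ are moderate and $I$ is an interval. Thus $\|B(\psi1_I)\|_1\ge1/L$. By Lemma \ref{nil} some level set of $\alpha$ has inverse moderate density. Apply this, with $\delta/2$, to the union of the small level sets. It follows that we may discard them. So $\alpha$ takes at most $\exp(\log^{1/4}N)$ values, and $\|B\|_{\infty\to1}\ge\delta/2$.

\emph{Polynomial bounds.} Let all level sets have density at most $\rho$, and put $L=\exp(\log^{1/3}N)$. On a level set, $B$ is the multiplier $\hat\nu_N(\alpha,\cdot)$. So we may change $\hat\nu_N$ by $O(L^{-c})$ at negligible cost. We show that the resulting operator has norm $O(\Lambda^{-c}+\Lambda^C\rho^c)$ for every $\Lambda\ge1$, up to negligible errors. This completes the proof.

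In Case I use $\sum G(\theta)I_N(\xi-\theta)1_{\|\xi-\theta\|_\infty\le N^{-1/2}}$, summed over $\h(\theta_1),\h(\theta_2)\le L$. We may then assume $\alpha(y)=\beta(y)+\tau(y)$ with $\h(\beta(y))\le L$ and $|\tau(y)|\le N^{-1/2}$. The operator becomes
\[\int\phi(u)\,e(\tau(y)P(Nu))\sum_{\h(\xi)\le L}G(\beta(y),\xi)\,e(\xi y)F_\xi(y+Q(Nu))\,du .\]
Here $F_\xi$ has frequencies of size at most $N^{-1/2}$, and $\sum\|F_\xi\|_2^2\le\|F\|_2^2$. By Bernstein's inequality we may treat $F_\xi$ as constant on intervals of length $N^{1/4}$. Lemma \ref{twist} then bounds the part with $\h(\beta)>\Lambda$ by $\Lambda^{-c}$. The part with $\h(\beta)\le\Lambda$ and $\h(\xi)>\Lambda^C$ is handled by Plancherel's theorem and \eqref{decay}, one $\beta$ at a time.

For each remaining pair $(\beta,\xi)$ we use $TT^*$. Substitute $Q(Nu)=tv$, so that $P(Nu)=tv-N^{d'}\gamma(v)$. As $N\to\infty$, $\gamma$ converges smoothly to a nonzero multiple of $v^{d'/d}$. The normalized kernel at $(y,y')$ is an integral with a smooth amplitude and phase
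\[t(\tau-\tau')v-N^{d'}\tau\gamma(v)+N^{d'}\tau'\gamma(v-h),\qquad h=(y'-y)/t .\]
The Wronskian of $1,\gamma'(v),\gamma'(v-h)$ has size $\gtrsim|h|$. By van der Corput's lemma the kernel is $O(\min(1,|h|^{-C}|t(\tau-\tau')|^{-1/3}))$. For given $y$, the $y'$ with $|t(\tau-\tau')|\le\rho^{-1/2}$ have density $O(\rho^{1/2})$. Schur's test gives $O(\rho^c)$.

In Case II use \eqref{circle}. The heights above $\Lambda$ contribute $O(\Lambda^{-c})$, by Lemma \ref{weights}(iii) with $f=e(\alpha(y)x)$ and $g=F(y)$. For each remaining frequency the $TT^*$ kernel is $O(\min(1,(t\|\alpha(y)-\alpha(y')\|)^{-1}))$, and we conclude as before.
\end{proof}

A \emph{dual function} on $\F_p^2$ is a convex combination of functions $\E_nf_1(x+P(n),y)f_2(x,y+Q(n))$ with $f_1,f_2$ bounded by $1$.

\begin{proposition}[Degree lowering]\label{lower}
If $\cD$ is a dual function and $\|\cD\|_2\ge\delta\ge\eps_N$, then $|\E_{x,y}\cD(x,y)a(x)b(y)|\gtrsim\delta^C$ for some $1$-bounded $a,b$.
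\end{proposition}

\begin{proof}
By \eqref{count}, $\|\cD\|_{s_0,s_0}\gtrsim\delta^C$. The conclusion amounts to $\|\cD\|_{1,1}\gtrsim\delta^C$. By symmetry it suffices to deduce $\|\cD\|_{s-1,s'}\gtrsim\delta^C$ from $\|\cD\|_{s,s'}\ge\delta$, for $s\ge2$, $s'\ge1$.

Let $\cD_\hh$, $\hh\in\F_p^k$, be the multiplicative derivative taken $s-2$ times along $e_1$ and $s'-1$ times along $e_2$. The hypothesis says that $\E_{\hh,y,y'}\|\cD_\hh(\cdot,y)\overline{\cD_\hh(\cdot,y')}\|_{U^2}^4\ge\delta^C$. Fix a suitable $y'$. We obtain a set $\Omega$ of pairs $(\hh,y)$, of density $\gtrsim\delta^C$, and $1$-bounded functions $u_\hh=a_\hh(x)b_\hh(y)e(\alpha_\hh(y)x)$ vanishing off $\Omega$, with
\begin{equation}\label{corr}
\E_x\cD_\hh(x,y)u_\hh(x,y)\gtrsim\delta^C\qquad\text{on }\Omega .
\end{equation}
Average over $\hh,y$. Only one factor of $\cD_\hh$ depends on all the $h_i$. Expand it as a dual function, and apply Cauchy--Schwarz once in each $h_i$. For a proportion $\gtrsim\delta^C$ of the pairs $(\hh^0,\hh^1)$ we obtain \eqref{count}, with $c\delta^C$ for $\delta$ and
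\[f_0=a(x)b(y)e(\alpha(y)x),\qquad\alpha=\sum_{\sigma\in\{0,1\}^k}(-1)^{|\sigma|}\alpha_{\hh^\sigma}.\]
Here $b$ is supported on $E=\{y:(\hh^0,y)\in\Omega\}$. Absorb $a$ into $f_2$, put $f_1'=f_1e(\alpha(y)x)$, and take Fourier transforms in $x$. The form becomes
\[\sum_\xi\E_yb(y)\hat f_1'(\xi,y)\,\E_ne\big((\xi-\alpha(y))P(n)\big)\hat f_2(-\xi,y+Q(n)).\]
By Parseval's identity, Proposition \ref{pop} applies to $\xi-\alpha$ for some $\xi$. So $\alpha$ has a popular value on $E$.

Now fix $\hh^1$. On a subset of $\Omega$ of density $\gtrsim\delta^C$ we have $\alpha_\hh(y)=\beta(\hh)+\sum_i\beta_i(\hh,y)$, with $\beta_i$ independent of $h_i$. Substitute this in \eqref{corr}, square, and extend to all $(\hh,y)$ by positivity. Expand the square in variables $x,x'$. Apart from the two fully shifted copies of $\cD$, every factor omits one of $y,h_1,\dots,h_k$. Cauchy--Schwarz in these $k+1$ variables gives $\|\cD\|_{s-1,s'}\gtrsim\delta^C$.
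\end{proof}

\begin{proof}[Proof of Theorem \ref{single}]
For $z\in X$, the function $1_{[t]^2}(x,y)\cD(T^xS^yz)$ is a dual function on $\F_p^2$: put the cutoff in $y$ into $f_1$ and the cutoff in $x$ into $f_2$. Apply Proposition \ref{lower} and integrate in $z$.

For the second claim localize in the same way, and assume \eqref{count} with $P=Q$. In the basis $-e_1,e_2-e_1$, the function paired with $f_1$ is a dual function. So we may replace $f_1$ by $a(y)b(x+y)$, with $c\delta^C$ for $\delta$. The form is then a convolution form in $y$ between $f_0a$ and $f_2b$, with multiplier $\hat\nu_N$. By \eqref{weyl} only $O(\delta^{-C})$ frequencies matter. For one of them, $\E_x|\E_yf_0(x,y)a(y)e(\xi y)|\gtrsim\delta^C$.
\end{proof}

\section{A maximal inequality for linear averages: matrix energies}

\begin{theorem}\label{max}
Let $\ff,\bg$ map $X$ to the unit ball of a finite-dimensional Hilbert space. Let $J_0\ge1$ and
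\[\Psi=\sup_{J\ge J_0}\E_{|j|\le J}\big(|\langle\ff,U^j\bg\rangle|+|\langle U^j\ff,\bg\rangle|\big).\]
Then, with absolute constants, $\big\|\sup_{J\ge J_0}\E_{|j|\le J}|\langle T^j\ff,S^j\bg\rangle|\big\|_1\ls\|\Psi\|_1^c$.
\end{theorem}

\subsection{The energy}
For a positive semidefinite matrix $\Gamma$ with eigenvalues $\gamma_a$, and a symmetric matrix $V$ written in its eigenbasis, put $\mathrm e(\Gamma)=\tr\Gamma^{3/2}$ and
\[H_\Gamma(V)=\sum_{a,b}\frac{V_{ab}^2}{\sqrt{\gamma_a}+\sqrt{\gamma_b}}=\frac1\pi\int_0^\infty\tr\big(((\Gamma+s)^{-1}V)^2\big)\sqrt s\,ds .\]
The Hessian of $\mathrm e$ is $\frac32H_\Gamma$. (Singular matrices are treated by adding $\eps I$.) The integral shows that $H_\Gamma$ decreases in $\Gamma$. Hence $\mathrm e$ is convex, and so is
\begin{equation}\label{concave}
(\Gamma,\Gamma')\mapsto2\mathrm e(\Gamma)+2\mathrm e(\Gamma')-\mathrm e(\Gamma+\Gamma').
\end{equation}
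Also, if $\pm V\le\Gamma$, then
\begin{equation}\label{gain}
\tfrac12\big(\mathrm e(\Gamma+V)+\mathrm e(\Gamma-V)\big)-\mathrm e(\Gamma)\gtrsim H_\Gamma(V).
\end{equation}

Let $X=(\Z/M\Z)^2$ with the coordinate shifts, and periodize all kernels. Let the Hilbert space be real, and let $G\colon X\to\R$. Define matrices
\[F_{01}=\bg(-x_1,x_0+x_1),\qquad F_{02}=\ff(x_0+x_2,-x_2),\qquad F_{12}=G(-x_1,-x_2),\]
where the Hilbert space coordinate is counted as part of the index $x_0$. For probability measures $\mu_0,\mu_1,\mu_2$ on $\Z/M\Z$, put $Y_{ij}=\mu_i^{1/2}F_{ij}\mu_j^{1/2}$, $Y_{ji}=Y_{ij}^{\mathsf T}$, and
\[\mathrm e_i=\mathrm e(Y_{ij}Y_{ji}+Y_{ik}Y_{ki}),\qquad\mathrm e_{ij}=\mathrm e(Y_{ij}Y_{ji})\qquad(\{i,j,k\}=\{0,1,2\}).\]
Then $\mathrm e_i$ is jointly convex in $(\mu_j,\mu_k)$, and by \eqref{concave} so is $2\mathrm e_{ij}+2\mathrm e_{ik}-\mathrm e_i$. Moreover $\mathrm e_i=\mathrm e(\Gamma_i)$, where $\Gamma_i=[Y_{ij}\ Y_{ik}]^{\mathsf T}[Y_{ij}\ Y_{ik}]$ is linear in $\mu_i$. So $\mathrm e_i$ is convex in $\mu_i$. Likewise $\mathrm e_{ij}$ is separately convex.

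A bar denotes the average over translations of $(\mu_0,\mu_1,\mu_2)$ by triples with sum zero. Thus $\bar{\mathrm e}_i$ is invariant under these translations, and $\bar{\mathrm e}_{ij}$ under all translations. Writing $t$ for $\wp_t$, define
\[\cE_t(G)=\sum_i\bar{\mathrm e}_i(t,t,t)+4\sum_{i<j}\bar{\mathrm e}_{ij}(t,t).\]
Clearly $\cE_t\ge0$ and $\cE_t(0)\ls1$.

\begin{lemma}\label{energy}
(i) Let $\psi_i=\wp_t*\tilde\psi_i$ for $i=0,1,2$, with $\tilde\psi_i$ real of mean zero and $|\tilde\psi_i|\le\wp_t$. Then
\[\Big|\int G\sum_m(\psi_0*\psi_1*\psi_2)(m)\langle T^m\ff,S^m\bg\rangle\Big|\ls\cE_t(G)-\cE_{2t}(G).\]
(ii) Suppose $G,G'$ have $L^2$ norm at most $\gamma\ls1$ on every row and column, with respect to every translate of $\wp_t$. Then $|\cE_t(G)-\cE_t(G')|\ls\gamma\|G-G'\|_1$.
\end{lemma}

\begin{proof}
(i) Take $\mu_i=\wp_{2t}$, and let $D_i$ be multiplication by $\psi_i/\wp_{2t}$, translated together with $\mu_i$. Then $\|D_i\|\le1$. The integral is the translation average of $\tr(D_0Y_{01}D_1Y_{12}D_2Y_{20})$.

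Let $H_i=H_{\Gamma_i}([Y_{ij}\ Y_{ik}]^{\mathsf T}D_i[Y_{ij}\ Y_{ik}])$. Let $s_a,s_b,s_c$ be the singular values of $Y_{01},Y_{12},Y_{20}$, and write each $D_i$ in the two adjacent systems of singular vectors. The trace equals $\sum s_as_bs_c(D_0)_{ca}(D_1)_{ab}(D_2)_{bc}$. Since $\Gamma_1$ is at most twice its block diagonal part,
\[H_1\gtrsim\sum_{a,b}\frac{s_a^2s_b^2}{s_a+s_b}(D_1)_{ab}^2,\]
and similarly for $H_0,H_2$. Split the trace according to which singular value is largest, breaking ties in a fixed order. Using $\|D_2\|\le1$ for each $a$, the part where $s_a$ is largest is at most
\[\sum_a\Big(\sum_{s_c\le s_a}s_as_c^2(D_0)_{ca}^2\Big)^{1/2}\Big(\sum_{s_b\le s_a}s_as_b^2(D_1)_{ab}^2\Big)^{1/2}\ls H_0+H_1 .\]
So it suffices to bound $\bar H_0+\bar H_1+\bar H_2$.

Write $t_a$ for the translate of $\wp_t$ by $a$. The measures $\wp_{2t}\pm\psi_0$ are the mixtures of the $t_a$ with weights $\wp_t\pm\tilde\psi_0$. By \eqref{gain} and convexity,
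\[c\bar H_0+\bar{\mathrm e}_0(2t,2t,2t)\le\E_{a\sim\wp_t}\bar{\mathrm e}_0(t_a,2t,2t).\]
The quantity $\bar{\mathrm e}_0(\mu_0,s,s)$ decreases in $s$, because $(\wp_{s+s'},\wp_{s+s'})$ is a mixture of the pairs $(s_b,s_{-b})$. Write $a=b+b'$ with $b,b'$ independent of law $\wp_{t/2}$. The right side is then at most $\E\,\bar{\mathrm e}_0(t,t_b,t_{b'})$. By Jensen's inequality for \eqref{concave}, this is at most
\[\bar{\mathrm e}_0(t,\tfrac{3t}2,\tfrac{3t}2)+2\sum_{j=1,2}\big(\bar{\mathrm e}_{0j}(t,t)-\bar{\mathrm e}_{0j}(t,\tfrac{3t}2)\big)\le\bar{\mathrm e}_0(t,t,t)+2\sum_{j=1,2}\big(\bar{\mathrm e}_{0j}(t,t)-\bar{\mathrm e}_{0j}(2t,2t)\big).\]
Add the corresponding inequalities at the other two vertices.

(ii) With $\Gamma=Y_{10}Y_{01}+Y_{12}Y_{21}$, the derivative of $\mathrm e_1$ in $G$ is $3\tr(\Gamma^{1/2}Y_{12}\dot Y_{21})$. By Cauchy--Schwarz,
\[|(\Gamma^{1/2}Y_{12})(x_1,x_2)|\le\Gamma(x_1,x_1)^{1/2}\|Y_{12}(\cdot,x_2)\|_{\ell^2}\ls\gamma\,\mu_1(x_1)^{1/2}\mu_2(x_2)^{1/2}.\]
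The terms $\mathrm e_2,\mathrm e_{12}$ are similar. Integrate from $G$ to $G'$ and average over translations.
\end{proof}

\subsection{Proof of Theorem \ref{max}}
Passing to $\ff\otimes\bar\ff$ and $\bg\otimes\bar\bg$, we may assume that the Hilbert space is real and all the inner products are nonnegative. It then suffices to bound the averages with kernels $\gamma_{t_k}$, where $t_k=10J_02^k$ for finitely many $k\ge0$. Here $\gamma\ge0$ is Schwartz, $\gamma(0)>0$, $\int\gamma=1$, and $\hat\gamma$ is supported in $[-1,1]$. Define $\varphi$ by $\hat\varphi=\hat\gamma+(1-\hat\gamma)\eta(\cdot/\eps)$. Replacing $\gamma$ by $\varphi$ costs $O(\eps)$. Put
\[a_k=\sum_j\varphi_{t_k}(j)\langle T^j\ff,S^j\bg\rangle,\qquad\mathcal R=\sup_k\sum_i\wp_{t_k}(i)(T^i+S^i)|a_k| .\]
Since $\wp_t(i)|\varphi_t(j)|\ls\eps^{-C}\wp_t(i+j)\wp_t(j)$, the function $\eps^C\mathcal R$ is dominated by the ergodic maximal functions of $\Psi$. So $\|\mathcal R\|_1\ls\eps^{-C}\|\Psi\|_1^{1/2}$. It remains to prove, for $0<\delta<1$, that
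\begin{equation}\label{linmax}
\big\|\sup_k|a_k|\big\|_1\ls\eps^{-C}\delta+\delta^{-9}\|\mathcal R\|_1 .
\end{equation}
By Calder\'on transference, with $M\to\infty$, we may take $X=(\Z/M\Z)^2$.

Let $E$ be the set where $\mathcal R\le\delta^9$, $|a_0|\le\delta/2$ and $\sup_k|a_k|\ge\delta$. As $\|a_0\|_1\le\|\mathcal R\|_1$, we need only show $\mu(E)\ls\eps^{-C}\delta$. On $E$ let $\beta$ be the first $k$ with $|a_k|\ge\delta$, and $\alpha$ the last $k<\beta$ with $|a_k|\le\delta/2$. Set
\[G_k=\delta^{-2}\operatorname{sgn}(a_\beta)\,1_E\,1_{\alpha<k\le\beta}.\]
Then $\sum_k\int G_k(a_k-a_{k-1})\ge\mu(E)/(2\delta)$ and $\sum_k\|G_k-G_{k-1}\|_1\le2\delta^{-2}$.

On the support of $G_k$ we have $|a_k|>\delta/2$ and $\mathcal R\le\delta^9$. So this support has density $O(\delta^8)$ in every horizontal or vertical segment of length $t_k$. Hence Lemma \ref{energy}(ii) applies to $G_k,G_{k-1}$ at scale $t_k$, with constant $O(\delta^2)$. The Fourier transform of $\varphi_{t_k}-\varphi_{t_{k-1}}$ is supported where $\eps/2\le t_k|\xi|\le2$. This kernel is therefore $O(\eps^{-C})$ times a triple convolution as in Lemma \ref{energy}(i). Telescoping gives
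\[\frac{\mu(E)}\delta\ls\eps^{-C}\sum_k\big(\cE_{t_k}(G_k)-\cE_{t_{k+1}}(G_k)\big)\ls\eps^{-C}\Big(1+\delta^2\sum_k\|G_k-G_{k-1}\|_1\Big)\ls\eps^{-C}.\]
This proves \eqref{linmax} and the theorem.\qed

\begin{corollary}\label{linconv}
$\E_{m\in[N]}T^mf\cdot S^mg$ converges almost everywhere.
\end{corollary}

\begin{proof}
Let $\mathcal I_S,\mathcal I_U$ be the invariant $\sigma$-algebras. We may assume $X$ is standard and pass to Host's magic extension \cite{H}. There $\E(g\mid\mathcal I_S\vee\mathcal I_U)=0$ implies
\begin{equation}\label{magic}
\E_{r,r'\in[H]}\|\E(S^rg\,\overline{S^{r'}g}\mid\mathcal I_U)\|_2\to0\qquad(H\to\infty).
\end{equation}
If $g$ is a product of an $S$-invariant and a $U$-invariant function, Birkhoff's theorem applies. By the maximal ergodic theorem it remains to consider $g$ satisfying \eqref{magic}. Take $\ff=(T^rf)_r$ and $\bg=(S^r\bar g)_r$ in $L^2([H])$. As $J\to\infty$, both $\E_j|\langle\ff,U^j\bg\rangle|^2$ and $\E_j|\langle U^j\ff,\bg\rangle|^2$ converge almost everywhere. The limits have the same integral, which is bounded by the expression in \eqref{magic}. Let $J_0\to\infty$ in Theorem \ref{max}, and then $H\to\infty$. The averages tend to zero.
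\end{proof}

\section{The large-scale estimate: selecting few scales}

Let $\omega=\nu^W*\lambda$ be $\delta$-small and $\cL=\cL(W)$. For $a,b\in\G$ and functions $u,v$ on $\G$ put
\[B_{a,b}(u,v)=\sum_{r\in\G^2}\omega(r)\,u(a+r_1)\,v(b+r_2).\]
Apply Theorem \ref{single} to the system $\G^2$ and let $N\to\infty$. For all $1$-bounded families $u_b,v_a$ this gives
\begin{equation}\label{smooth}
\E_{a,b}|B_{a,b}(u_b,v_a)|\ls\delta^c .
\end{equation}
Let $\varpi$ be the second marginal of $\nu^W*|\lambda|$.

\begin{lemma}[Selection]\label{select}
Let $\rho_k$ be a finite sequence of bounded functions on $X\times\G^2$ whose $r$-variation has $L^2$ norm $O_r(1)$ for all $r>2$. For $0<\eps<1/2$ there are $n\le(\cL/\eps)^C$ measurable indices $k_1(z),\dots,k_n(z)$ with
\[\int_X\E_b\max_k\min_i\sum_{s,s'}\varpi(s)\varpi(s')\,|\rho_k-\rho_{k_i(z)}|(z,b+s,b+s')\ls\eps .\]
\end{lemma}

\begin{proof}
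For $n,n'\in\prod_{\ell\mid W}\Z_\ell$ let $\Delta=\prod_{\ell\mid W}\ell^{\min(v_\ell Q'(n),v_\ell Q'(n'))}$. Then $\E\Delta^c\ls1$. Put
\[\mathsf K\rho(b)=\E_{n,n'}\Delta^{-2}\rho(b+Q(n),b+Q(n')).\]
We claim that $\|\mathsf K\|_{2\to2s}\le\cL^C$ for some $s>1$.

On $\Z_\ell$, let $\sigma_v$ be the density of the image under $Q$ of Haar measure on $\{v_\ell Q'=v\}$. Then $\sigma_v\le d\ell^v$, and $\int\sigma_v\ls\ell^{-\max(1,cv)}$ for $v\ge1$. So $\sigma_+=\sum_{v\ge1}\sigma_v$ has $\|\sigma_+\|_1\ls1/\ell$ and $\|\sigma_+\|_s\ls1$ for $s$ near $1$. The factor of the kernel of $\mathsf K$ at $\ell$ is at most $\sigma_0\otimes\sigma_0+C(1\otimes\sigma_++\sigma_+\otimes1)$. Writing $\star$ for correlation, the factor of $\mathsf K\mathsf K^*$ is dominated by convolution with
\[(\sigma_0\star\sigma_0)^2+C/\ell+C\,\sigma_+\star\sigma_+ .\]
Now $\sigma_0$ is at most the counting function of $Q$ modulo $\ell$. So Weil's bound gives $\|\sigma_0\star\sigma_0\|_4\le1+C/\ell$. The displayed function thus has $L^s$ norm at most $1+C/\ell$, and Young's inequality proves the claim.

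Fix $2<r<2s$. Outside a set of measure $O(\eps)$, Minkowski's inequality bounds the $r$-variation of $\rho_k(z)$ in $L^2(\G^2)$ by $1/\eps$. The family $\{\rho_k(z)\}$ then contains a $\gamma$-net of size $O((\eps\gamma)^{-r})$ for every $\gamma<1$. Link each point of the $2^{-j-1}\gamma$-net to a nearest point of the $2^{-j}\gamma$-net, and bound the maximum over the links by an $\ell^{2s}$ sum. If $\rho_k'$ is the end of the chain starting at $\rho_k$, we get
\[\E_b\max_k\mathsf K|\rho_k-\rho_k'|\ls\cL^C\eps^{-1}\gamma^{1-r/2s}.\]
The same chains work after translating either argument, which accounts for $|\lambda|$. Finally $1\le\Lambda^2\Delta^{-2}+1_{\Delta>\Lambda}$. Choose $\Lambda=\eps^{-C}$ and then $\gamma=(\eps/\cL)^C$.
\end{proof}

\begin{proposition}\label{core}
For any system and any $1$-bounded functions $\ff_b,\bg_a$ on $X\times\G$,
\[\E_{a,b}\Big\|\sup_J\E_{|j|\le J}|B_{a,b}(T^j\ff_b,S^j\bg_a)|\Big\|_1\ls\delta^c\cL^C .\]
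\end{proposition}

\begin{proof}
Each $B_{a,b}$ is an inner product in $L^2(|\omega|)$. By Theorem \ref{max} and the symmetry between $P$ and $Q$, it suffices to bound $\E_{a,b}\int\sup_J\E_j|B_{a,b}(\ff_b,U^j\bg_a)|^2$, over finitely many $J$. The inner average is a linear functional of $\rho_J=\E_jU^j(\bg_a\otimes\bar\bg_a)$, dominated by the one in Lemma \ref{select}. At a cost $O(\eps)$ we may therefore restrict $J$ to $n$ values, which depend on $(z,a)$ but not on $b$. For each of them the average over $b$ is at most
\[\beta(z,a)=\sup_{|v|\le1}\E_b|B_{a,b}(\ff_b(z),v)|^2 .\]
By \eqref{smooth}, $\E_a\beta(z,a)\ls\delta^c$. The total is $O(\eps+(\cL/\eps)^C\delta^c)$.
\end{proof}

The next lemma is an instance of Stein's superposition argument \cite{St}.

\begin{lemma}[Superposition]\label{super}
Let $\mathcal M_i=\sup_{\kappa\in\mathcal K_i}|A[\kappa]|$, where all the kernels have $\ell^1$ norm $O(1)$. Suppose that on every system $\mathcal M_i$ maps $L^3\times L^3\to L^{3/2}$ with norm $O(1)$ and $L^\infty\times L^\infty\to L^1$ with norm at most $\delta$. If $f_i,g_i$ are uniformly bounded and $\sum_i(\|f_i\|_2^2+\|g_i\|_2^2)\ls1$, then $\|\sup_i\mathcal M_i(f_i,g_i)\|_1\ls\delta^c$.
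\end{lemma}

\begin{proof}
By truncation, $\mathcal M_i$ maps $L^4\times L^4\to L^1$ with norm $O(\delta_1^2)$, where $\delta_1=\delta^c$. Let $m_i=\|f_i\|_2^2+\|g_i\|_2^2$ and $n=\lceil1/m_i\rceil$. On the product system $X^n$ let $F=\sum_k\pm f_i(z_k)$ and $F'=\sum_k\pm g_i(z_k)$, with independent random signs. Their $L^4$ norms are $O(1)$ on average. Also $\max_k\mathcal M_i(f_i,g_i)(z_k)\le\E_\pm\mathcal M_i(F,F')$. By independence of the $z_k$,
\[\min\big(1,n\,\mu\{\mathcal M_i(f_i,g_i)>\delta_1\}\big)\ls\delta_1 .\]
For small $\delta$ the set thus has measure $O(\delta_1m_i)$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
It suffices to estimate $T^aS^bM_N^\omega$ on average over $a,b\in[W]$.

\emph{Case II.} For $s\in[W]$ put $\ff_b(s-b)=T^{s-b}S^bf$ and $\bg_a(s-a)=T^aS^{s-a}g$. Writing $m=Wj+s-a-b$ gives
\[T^aS^bM_N^\omega=\sum_jW\Phi_t(Wj)B_{a,b}(T^{Wj}\ff_b,S^{Wj}\bg_a)+O(W/N).\]
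Now apply Proposition \ref{core} to $T^W,S^W$. The convergence of $M_N^W$ follows from Corollary \ref{linconv} by freezing $w_W$ and summing by parts.

\emph{Case I.} For $s\in[W]$ put $\ff_b(s)=T^sS^bf$ and $\bg_a(s)=T^aS^sg$. If $\|\Psi\|_{L^1(\R^2)}\ls1$ and $\hat\Psi$ is supported in $|\xi|\ls N^{-1/2}$, then
\begin{equation}\label{block}
T^aS^bA[W^2\omega\Psi]=\sum_{j,j'}W^2\Psi(Wj,Wj')B_{a,b}(T^{Wj}\ff_b,S^{Wj'}\bg_a)+O(WN^{-1/2}).
\end{equation}
Let $\Phi_N^0$ be the first marginal of $\Phi_N$, so that $|\Phi_N^0|\ls\wp_t$. We compare $\Phi_N$ with the straight kernel $\Phi_N^\flat(v)=\Phi_N^0(v_1)\check\eta_{N^{d'}}(v_2-v_1)$.

For $\Psi=\Phi_N^\flat$, the main term of \eqref{block} is $\sum_jW\Phi_N^0(Wj)B_{a,b}(T^{Wj}\ff_b,S^{Wj}\bg_{a,N})$, where $\bg_{a,N}=\sum_j\check\eta_{N^{d'}/W}(j)S^{Wj}\bg_a$. Apply Lemma \ref{select} to $\rho_N=\bg_{a,N}\otimes1$. It lets us replace $\bg_{a,N}$ by one of $n$ functions independent of $N$ and $b$. By the maximal ergodic theorem the error is $O(\eps^{1/2})$. Applying Proposition \ref{core} to each of the $n$ functions gives the required bound.

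Decompose $\Phi_N-\Phi_N^\flat$ smoothly in $\xi_2$. Let $\Psi_{N,j}$ be the piece with $|\xi_2|\sim2^jN^{-d'}$, for $|j|\le C\log\log N$; two remainders are left. Then
\begin{equation}\label{hh}
\|W^2\omega\Psi_{N,j}\|_*\ls\min(\delta,2^{-|j|})^c .
\end{equation}
Indeed, the bound $\delta^c$ follows from \eqref{block} and \eqref{smooth}. For $j\le2$ we have $\|\Psi_{N,j}\|_1\ls2^j$, because $\xi_2R(Nu)=O(2^j)$. For $j>2$ only $\Phi_N$ contributes, and we use \eqref{thick}, \eqref{cut}, \eqref{decay} and Theorem \ref{single}. The last two arguments bound the remainders by $(\log N)^{-2}$, whose sum over $N\ge N_*$ is $O(\delta)$.

On the support of $\hat\Psi_{N,j}$ we have $|\xi_1+\xi_2|\le N^{-d'-1/2}$, so also $|\xi_1|\sim2^jN^{-d'}$. We may therefore replace $f,g$ by their smooth projections to $\dist(\xi,W^{-1}\Z)\sim2^jN^{-d'}$. These are bounded, and square summable over $N$ in $L^2$. Apply Lemma \ref{super} for each $j$, with $N$ as the index. Summing over $j$ proves the maximal estimate.

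For convergence take $\omega=\nu^W$. By the same argument, the part of the symbol with $|\xi_2|\gtrsim2^{j_0}N^{-d'}$ contributes $O(2^{-cj_0})$ to the $L^1$ norm of the $\limsup$. In the other part, $g$ enters through smooth $S^W$-averages of length $2^{-j_0}N^{d'}\to\infty$. By Birkhoff's theorem and the maximal ergodic theorem we may replace these by their $S^W$-invariant limits. What remains is a finite combination of smooth $T^W$-averages of $f$, which converge. Let $j_0\to\infty$.
\end{proof}

\section{The small-scale estimate for independent polynomials: sunflowers}

We prove Theorem \ref{small} in Case I. Use the notation of Theorem \ref{iw}, with $H=2^{K/4}$ and $2^K\le N<2^{2K}$. Implied constants may now depend on $C_0$; the exponents in \eqref{decay}, \eqref{weyl} and Theorem \ref{single} do not.

Let $\Sigma_q$, $q\in\cQ$, consist of the $\theta\in\Sigma$ for which the primes above $K_1$ dividing $\h(\theta)$ have product $q$. Let $f_\theta=\eta(H(\cdot-\theta))(T)f$, $f_q=\sum_{\theta\in\Sigma_q}f_\theta$ and $\Pi f=\sum_qf_q$. Define the same objects for $g$, using $S$. By inclusion--exclusion $|f_q|\ls1$, and by orthogonality $\sum_q\|f_q\|_2^2\le1$.

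\subsection{Passing to the model}
By \eqref{weyl} and \eqref{cut}, $A_N(f,g-\Pi g)$ and $A_N(f-\Pi f,\Pi g)$ have cut norm $O(K^{-cC_0})$. By Theorem \ref{iw} with large $r$, truncating the arguments at height $K$ changes them by $O(K^{-C_0})$ in $L^4$. So Theorem \ref{single} gives, for large $C_0$,
\[\|A_N(f,g)-A_N(\Pi f,\Pi g)\|_2\ls K^{-2}.\]
Let $q,q'\in\cQ$ and $V=W(qq')^D$. Suppose $\xi$ is within $2/H$ of $\theta\in(V^{-1}\Z)^2$. By \eqref{weyl}, $|\hat\nu_N(\xi)|\ls N^{-c}$ unless $\hat\Theta_N(\xi-\theta)=1$. Theorem \ref{single}, \eqref{cut} and \eqref{thick} therefore give $\|(A_N-M_N^V)(f_q,g_{q'})\|_2\ls\eps_N$. There are $K^{O(1)}$ pairs $q,q'$. So we may replace $A_N$ by
\[\mathcal A_N=\sum_{v\in\Z^2}\Phi_N(v)\,\E_{n\in\hat\Z}\,\ff(v_1;P(n))\,\bg(v_2;Q(n)),\]
where $\ff=\sum_q\ff_q$, $\ff_q(v;r)=\sum_{\theta\in\Sigma_q}e(\theta(r-v))T^vf_\theta$, and similarly for $\bg$.

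Fix $b\in\cQ$ and a class $r$ modulo $Wb^D$, and let $s$ be the coordinate modulo $q^D$. Then, pointwise on $X$,
\begin{equation}\label{bessel}
\sum_{q:\,bq\in\cQ}\E_s|\ff_{bq}(v;r,s)|^2\ls1 .
\end{equation}
Indeed, after inclusion--exclusion over $b'\mid b$, the Fourier coefficients in $s$ are smoothed Fourier coefficients of the bounded sequence $T^mf$, $m\equiv r\pmod{Wb'^D}$. They are taken at well separated frequencies, so the large sieve applies.

The law of $P(n)$ modulo $\ell^D$ is at most $d$ times the uniform measure plus a measure of mass $O(1/\ell)$. So \eqref{bessel} yields
\begin{equation}\label{bessel2}
\sum_q\E_n|\ff_q(v;P(n))|^2\ls\sum_{b\in\cQ}b^{-1}\ls\log K .
\end{equation}

\subsection{Only shared primes matter}
Put $Y_{q,N}=M_N^{Wq^D}(f_q,g_q)$, so that $Y_{1,N}=M_N^W(f,g)$. We claim that
\begin{equation}\label{diag}
\Big\|\sup_N\Big|\mathcal A_N-\sum_qY_{q,N}\Big|\Big\|_1\ls K^{-c}.
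\end{equation}
Let $E_\ell$ average over the coordinate $\Z_\ell$ of $n$. The operators $\Delta_q=\prod_{\ell\mid q}(1-E_\ell)\prod_{\ell\nmid q,\,\ell>K_1}E_\ell$ are mutually orthogonal projections. Put
\[\cS_f(v)=\sum_{q\in\cQ}\big\|\Delta_q[\ff(v;P(\cdot))]-\ff_q(v;P(\cdot))\big\|_{L^2(\hat\Z)}^2 .\]
Expand the average over $n$ in $\mathcal A_N$ by the $\Delta_q$. Both marginals of $|\Phi_N|$ are $O(\wp_t)$. By Cauchy--Schwarz and \eqref{bessel2}, it suffices to show $\|\sup_N\sum_v\wp_t(v)\cS_f(v)\|_2\ls K^{-c}$, and the same for $g$.

The function $\cS_f(v)$ is a fixed quadratic form in the $e(-\theta v)T^vf_\theta$. Hence $\sum_v\wp_t(v)\cS_f(v)$ arises from $\cS_f(0)$ through the multiplier $\exp(-2\pi t\dist(\xi,\Sigma-\Sigma))$. This is monotone in $t$. The Rademacher--Menshov inequality bounds the maximal function by $O(\log K\,\|\cS_f(0)\|_2)$. By orthogonality of the $f_\theta$ and \eqref{decay},
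\[\|\cS_f(0)\|_1=2\sum_q\sum_{\theta\in\Sigma_q}\|f_\theta\|_2^2\Big(1-\prod_{\ell\mid q}\big(1-|G(\theta_\ell,0)|^2\big)\Big)\ls K^{-c}.\]
Moreover $\|\ff(0;r)\|_6=\|\Pi f\|_6$ for every $r$, since only sextuples with $\sum\pm\theta_i=0$ contribute. With \eqref{bessel2} this gives $\|\cS_f(0)\|_3\ls\log^2K$. Interpolation proves \eqref{diag}.

\subsection{Isolating one denominator}
It remains to bound $\sup_N\sum_{q>1}|Y_{q,N}|$. For nonnegative numbers $y_q$, $q\in\cQ$, and any $k$,
\begin{equation}\label{sun}
\Big(\sum_qy_q\Big)^k\ls_k\max_qy_q^k+\sum_{b,q_1,\dots,q_k}\prod_{i=1}^ky_{bq_i},
\end{equation}
where $b,q_1,\dots,q_k$ are pairwise coprime and all $q_i>1$. To see this, put $y(b)=\sum_{b\mid q}y_q$, and choose $b$ maximizing $(4kD)^{\#\{\ell\mid b\}}y(b)$. Then $y(b\ell)\le y(b)/(4kD)$ for $\ell\nmid b$. So either $y_b\ge y(b)/2$, or, whatever $q_1,\dots,q_{i-1}$ are, the admissible $q_i$ carry weight at least $y(b)/4$.

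We take $y_q=|Y_{q,N}|1_{q>1}$. We have $Y_{q,N}=M_N^{\omega_q}(f_q,g_q)$, where $\hat\omega_q(\theta)=G(\theta)1_{q\mid\h(\theta_1)}$ defines a $K^{-c}$-small function modulo $Wq^D$. Its maximal operator is bounded from $L^3\times L^3$ to $L^{3/2}$, by Cauchy--Schwarz and the maximal ergodic theorem on residue classes. Theorem \ref{large} and Lemma \ref{super} give
\[\Big\|\max_{q>1}\sup_N|Y_{q,N}|\Big\|_1\ls K^{-c}.\]

We finish by showing that, for each $N$, the last sum in \eqref{sun} has integral $O_k(K^{-ck})$, with $c$ independent of $k$. For large $k$ this can be summed over the $K$ values of $N$.

Fix $b,q_1,\dots,q_k$, and put $V=\prod q_i^D$ and $W'=Wb^D$. In the $i$-th factor, move the sum over $v=v^{(i)}$ and the average over $n_i$ modulo $W'$ outside the absolute value. By the Chinese remainder theorem the product becomes $|\E_{n\bmod V}F(P(n))F'(Q(n))|$. Here $F(s)=\prod_i\ff_{bq_i}(v_1^{(i)};P(n_i),s)$, and $F'$ is formed from $\bg$ in the same way. All frequencies of $F$ have height divisible by $\prod q_i\ge K_1^k$.

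If functions $u_y$ on $\Z/V\Z$ have only such frequencies, then for all $u'_x$
\begin{equation}\label{L2}
\E_{x,y}\big|\E_nu_y(x+P(n))\,u'_x(y+Q(n))\big|\ls_kK^{-ck}\|u\|_{L^2((\Z/V\Z)^2)}\|u'\|_{L^2((\Z/V\Z)^2)}.
\end{equation}
With $L^\infty$ norms this is \eqref{smooth}; the projection to these frequencies has a kernel of mass $O_k(1)$. With $L^s$ norms for a fixed $s<2$, it holds with constant $O_k(1)$. Indeed, after moving the absolute values inside, the left side is a convolution form with the law of $(P,-Q)$. The part of that convolution at height $m$ has $L^2$ norm $O(m^{-c})$ and $L^1\to L^\infty$ norm at most $m^2$, and $V$ has $O_k(1)$ divisors. Bilinear interpolation proves \eqref{L2}.

For $0\le x\le V$ we have $T^{W'x}F(s)=F(s+W'x)+O_k(2^{-K/5})$, and similarly for $F'$ and $S$. Average over the points $T^{W'x}S^{W'y}z$, $x,y\in[V]$, and use \eqref{L2}. Up to a negligible error, the integral of the product is
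\[\ls_kK^{-ck}\int\big(\E_s|F|^2+\E_s|F'|^2\big).\]
Average $\E_s|F|^2$ over the $n_i$ and sum over the $q_i$. The result is at most $\prod_i\mathcal N_b(v_1^{(i)})$, where $\mathcal N_b(v)=\E_n\sum_q\E_s|\ff_{bq}(v;P(n),s)|^2$. By \eqref{bessel}, $\mathcal N_b\ls1$. Also $\sum_b\int\mathcal N_b(v)=\sum_{b,q}\|f_{bq}\|_2^2\ls1$. The same holds for $F'$. This proves the claim, and with it Theorem \ref{small} in Case I.

\section{The small-scale estimate for equal polynomials: a square function}

We now prove Theorem \ref{small} in Case II, for real $f,g$. Write $W=W_K$, and recall that $K_1=\lfloor K^{1-\iota}\rfloor$. We assume $\iota<1/100$.

\subsection{Passing to the model}
Let $\tilde\nu=\Phi_t\sum_{b\le L}\chi_b$ be the kernel in \eqref{circle}, and let $Z=A_N-A[\tilde\nu]$. Then $\|Z\|_\square\ls L^{-c}$ by \eqref{cut}, and $\|Z\|_r\ls_r1$ for all finite $r$ by Lemma \ref{weights}(iii). Truncate $Z$ at height $\log N$ and use the second part of Theorem \ref{single}. We find that $\int ZA_N$ is smaller than any power of $1/\log N$.

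Next, for any $\theta$,
\[T^xS^yA[\Phi_te(\theta\,\cdot)]=\sum_s\Phi_t(s-x-y)\,e(\theta(s-x-y))\,T^{s-y}S^yf\cdot T^xS^{s-x}g .\]
For $x,y\in[t]$, Fourier inversion of $\Phi$ writes this as a combination of products $a(x)b(y)$ of bounded total mass. Using this for heights up to $\Lambda$ and Lemma \ref{weights}(iii) above $\Lambda$, we get $|\int ZA[\tilde\nu]|\ls\Lambda^2L^{-c}+\Lambda^{-c}$. Hence $\|Z\|_2\ls K^{-2}$.

Every $K_1$-smooth number up to $K^{C_0}$ divides $W$. So for large $C_0$, Lemma \ref{weights}(iii) gives, for $2^K\le N<2^{2K}$,
\[A_N-M_N^W=\sum_{1<aq\le K^{C_0}}A[\Phi_tw_W\chi_a\chi_q]+O_{L^2}(K^{-2}).\]
Here $a$ is squarefull, $q$ is squarefree, and $a,q,W$ are pairwise coprime.

Consider first $q=1$. Write $a=a'a''$, where $a''$ contains the primes above $K^{1+\iota}$. By \eqref{tau}, the terms with $a''=1$ are bounded pointwise by a constant times
\[\prod_{K_1<\ell\le K^{1+\iota}}(1+C/\ell)-1\ls\iota\]
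for large $K$. For the terms with $a''>1$, freeze $w_W\chi_{a'}$ and use Lemma \ref{weights}(ii). Their sum has squared $L^2$ norm at most $K^{-1-\iota+o(1)}$, which can be summed over $N$.

For the terms with $q>1$, freeze $w_W\chi_a$, at a total cost $K^{o(1)}$. The following proposition then completes the proof.

\begin{proposition}\label{square}
Let $\omega$ be as in Lemma \ref{weights}(i), where $\cS\subset(1,K^{C_0}]$ and all prime factors of its elements exceed $K_1$. Let $t$ run over $O(K)$ consecutive terms of a geometric progression of ratio $2$, with $t\ge2^{K/2}$. Then $\|\sup_t|A[\Phi_t\omega]|\|_2\ls K^{-c}$.
\end{proposition}

\subsection{Telescoping}
Let $\hat\gamma=\cos^2\zeta$, where $\zeta\colon\R\to[0,\pi/2]$ is smooth and even, vanishes on $[-1,1]$, and equals $\pi/2$ off $[-2,2]$. Write $\Phi=\gamma+\sum_{n\in\Z}2^{-|n|}\psi^{(n)}_{2^n}$, where the $\hat\psi^{(n)}$ are uniformly smooth and supported in $1/2\le|\xi|\le2$. The terms with $|n|>C\log K$ are negligible. By the Rademacher--Menshov inequality it suffices to prove
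\begin{equation}\label{sq}
\sum_i\|A[\kappa_i\omega]\|_2^2\ls K^{-c}
\end{equation}
for $O(K)$ scales $t_i\ge2^{K/3}$ with $t_{i+1}\ge2t_i$, in two situations:
\begin{itemize}
\item $\kappa_i=\gamma_{t_i}-\gamma_{t_{i+1}}$;
\item $t_{i+1}=32t_i$ and $\kappa_i=\psi_{4t_i}$, where $\psi=c\psi^{(n)}$ has $|\hat\psi|\le1/2$.
\end{itemize}
In both, $\hat\vartheta_i=(\hat\gamma_{t_i}^2-\hat\gamma_{t_{i+1}}^2-|\hat\kappa_i|^2)^{1/2}$ is a smooth bump at scale $1/t_{i+1}$. Put
\[\sigma_i=\gamma_{t_i}^{\otimes2}-\gamma_{t_{i+1}}^{\otimes2}-\kappa_i^{\otimes2}-\vartheta_i^{\otimes2}.\]
Then $\sum_m\sigma_i(m+h,m)=0$ for every $h$. After expanding $\kappa_i^{\otimes2}$, each remaining tensor has a factor at a scale comparable to $t_{i+1}$. Hence
\begin{equation}\label{canc}
\Big|\sum_m\sigma_i(m+h,m)e(\xi m)\Big|\ls\wp_{t_{i+1}}(h)\,\mathfrak m_i(\|\xi\|),\qquad\mathfrak m_i(x)=\min(1,t_{i+1}x)1_{x\le4/t_i}.
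\end{equation}

Put $f_h=f\,T^hf$ and $g_h=g\,S^hg$. For a function $\Omega(h,m)$ define
\[\cQ_\Omega(\sigma)=\sum_{h,m}\sigma(m+h,m)\,\Omega(h,m)\int f_h\,U^mg_h,\qquad\cS_\Omega=\sum_i\cQ_\Omega(\kappa_i^{\otimes2}+\vartheta_i^{\otimes2}).\]
If $t_-,t_+$ are the first and last scales, then
\begin{equation}\label{tel}
\cS_\Omega=\cQ_\Omega(\gamma_{t_-}^{\otimes2})-\cQ_\Omega(\gamma_{t_+}^{\otimes2})-\sum_i\cQ_\Omega(\sigma_i).
\end{equation}
We use the three functions $\Omega_*=\omega(m+h)\omega(m)$, $\Omega_0=c_h(0)$ and $\Omega_V=V1_{V\mid h}$. The corresponding values of $\cQ_\Omega(\kappa^{\otimes2})$ are
\[\|A[\kappa\omega]\|_2^2,\qquad\sum_\xi|\hat\omega(\xi)|^2\|A[\kappa e(\xi\,\cdot)]\|_2^2,\qquad\sum_{\xi\in V^{-1}\Z/\Z}\|A[\kappa e(\xi\,\cdot)]\|_2^2 .\]
Let $\varsigma_F$ be the spectral measure of $F$ for $U$. For a finite set $\Xi\subset\Q/\Z$ put
\[\mathcal Z_V(\Xi)=\sum_i\sum_{V\mid h}V\wp_{t_{i+1}}(h)\int\mathfrak m_i(\dist(\xi,\Xi))\,d(\varsigma_{f_h}+\varsigma_{g_h})(\xi).\]

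\begin{lemma}\label{onefn}
(i) If $V,V'\le2^{K/10}$, then $\mathcal Z_V(V'^{-1}\Z/\Z)\ls1$.

(ii) If all elements of $\Xi$ have height at most $K^{2C_0}$, then $\mathcal Z_1(\Xi)\ls K^{3/4}\log^2K$.
\end{lemma}

\begin{proof}
We treat $f$; the argument for $g$ is the same.

(i) Let $E(s,s')=\sum_{h,m}\wp_{s/V}(h)\wp_{s'/V'}(m)\int f_{Vh}\,U^{V'm}f_{Vh}$. The integral is positive definite in $m$ for fixed $h$, and in $h$ for fixed $m$. So $E\in[0,1]$ decreases in each variable. Since $\mathfrak m_i(x)\ls e^{-2\pi t_ix}-e^{-2\pi t_{i+1}x}$, the $i$-th term is at most a constant times
\[E(t_{i+1},t_i)-E(t_{i+1},t_{i+1})\le E(t_i,t_i)-E(t_{i+1},t_{i+1}).\]

(ii) Let $\Sigma\supset\Xi$ be the set of Theorem \ref{iw}, with $2C_0$ for $C_0$. Distances below $1/(Kt_{i+1})$ contribute $O(1)$ in total. Let $\Pi_i$ be the function of $U$ given by a difference of two multipliers from that theorem. We choose it nonnegative, equal to $1$ where $1/(Kt_{i+1})\le\dist(\xi,\Sigma)\le4/t_i$, and supported in a constant enlargement of that set. Split the indices into $O(\log K)$ classes, so that $t_{i'}\ge K^2t_{i+1}$ for $i<i'$ in one class. We must bound
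\[\sum_i\int f\,\cD_i,\qquad\cD_i=\sum_h\wp_{t_{i+1}}(h)\,T^hf\cdot\Pi_if_h .\]
Let $i<i'$. The product $\Pi_if_h\cdot\Pi_{i'}f_{h'}$ has $L^2$ norm $O(\log^2K)$. Its spectrum lies in
\[O_i=\{c/(Kt_{i+1})\le\dist(\xi,\Sigma+\Sigma)\le C/t_i\},\]
and these sets are disjoint. As $\wp_{t_{i+1}}*\wp_{t_{i'+1}}\ls\wp_{t_{i'+1}}$,
\[\sum_{i<i'}\Big|\int\cD_i\cD_{i'}\Big|\ls\log^2K\sum_h\wp_{t_{i'+1}}(h)\sum_i\|1_{O_i}(U)f_h\|_2\ls K^{1/2}\log^2K\]
for each $i'$. So $\|\sum_i\cD_i\|_2\ls K^{3/4}\log K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{square}]
Subtract \eqref{tel} for $\Omega_0$ from \eqref{tel} for $\Omega_*$. The boundary terms are $O(K^{-c})$, by Lemma \ref{weights}(i) and the large sieve. So \eqref{sq} follows once we bound $\cS_{\Omega_0}$ and $\sum_i|\cQ_{\Omega_*-\Omega_0}(\sigma_i)|$.

Since $K_1^2>2K^{1.7}$, a nonzero frequency of $\omega$ or $\Omega_*$ of height at most $2K^{1.7}$ has prime height. For dyadic $H$ with $K_1\ls H\le K^{1.7}$, split the primes in $(H,2H]$ into $O(H/K_1)$ groups of at most $K_1$ primes. Each group has product $V\le2^{K/10}$.

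By \eqref{tel}, \eqref{canc} and Lemma \ref{onefn}(i), $\cS_{\Omega_V}\ls1$ for each such $V$. Weil's bound gives $|\hat\omega(\xi)|^2\ls1/\h(\xi)$. Using the large sieve for the larger heights, we obtain
\[\cS_{\Omega_0}\ls\sum_{H\le K^{1.7}}\frac1H\cdot\frac H{K_1}+K\cdot K^{-1.7}\ls K^{-c}.\]

By Lemma \ref{weights}(i) with large $r$, we may discard the $h$ for which $|c_h(\theta)|>K^{0.01}\h(\theta)^{-1/2}$ for some $\theta$. Use \eqref{canc} and the spectral theorem. Apply Lemma \ref{onefn}(i) to each group, and Lemma \ref{onefn}(ii) to the heights above $K^{1.7}$. This gives
\[\sum_i|\cQ_{\Omega_*-\Omega_0}(\sigma_i)|\ls K^{-1}+K^{0.01}\Big(\sum_{H\le K^{1.7}}H^{-1/2}\frac H{K_1}+K^{-0.85}K^{3/4}\log^2K\Big)\ls K^{-c}.\qedhere\]
\end{proof}

This completes the proof of Theorem \ref{small}, and hence of Theorem \ref{main}.

\section{Failure of the maximal inequality on the line of duality}\label{s:fail}

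\begin{proposition}
Let $\deg P=\deg Q=d\ge1$ and $\frac1{p_1}+\frac1{p_2}=1$. Then Theorem \ref{main}(iii) fails for some action on $\Z^2$.
\end{proposition}

\begin{proof}
Taking for $T,S$ suitable powers of the coordinate shifts, we may assume that the leading coefficients are equal and positive. Let $H$ be large and $M=H^3$. Let $f=g$ be the indicator of $\{|x|,|y|\le M,\ |x+y|\le2H\}$. Then $\|f\|_{p_1}\|g\|_{p_2}\ls MH$.

Let $|x|,|y|\le M/2$, and suppose $s=-(x+y)$ lies in $[H,H^{1+1/d}]$. Take $N=Cs^{1/d}$, so that $|Q(n)-P(n)|\le H$ for $n\le N$. A proportion $\gtrsim H/s$ of these $n$ satisfy $|P(n)-s|\le H$. Hence $A_N^{P,Q}(f,g)(x,y)\gtrsim H/s$. The maximal function therefore has $\ell^1$ norm $\gtrsim MH\log H$.
\end{proof}

\end{document}
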